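\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\EndProof}{\hfill $\square$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\numberwithin{equation}{section}

\title{The Failure of Virtual Triviality for Flat Vector Bundles with Holonomy in $\SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

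\begin{abstract}
We prove that for $n\geq5$ the standard flat $\R^n$-bundle is stably nontrivial over every finite index subgroup of $\SL(n,\Z)$. Hence the virtual triviality theorem of Deligne-Sullivan \cite{DS75} fails for real bundles even when the holonomy is integral. The obstruction is the spin characteristic class $p_1/2$, and the base may be taken to have dimension four, which is optimal. We deduce that $\SL(n,\Z)\backslash\SL(n,\R)/\SO(n)$ has a finite cover with a string structure if and only if $n$ is even or $n=3$.
\end{abstract}
\maketitle

\section{Introduction}

A vector bundle is called virtually trivial if it becomes trivial on a finite cover of its base. Milnor \cite{M58} found flat plane bundles over surfaces with nonzero rational Euler class, and these are not virtually trivial. In the opposite direction, Deligne-Sullivan \cite{DS75} proved that every flat complex vector bundle over a finite complex is virtually trivial. For real bundles the Euler class is not the only obstruction: Millson \cite{M79} and Deligne \cite{D78} constructed flat $\SL(n,\R)$-bundles, for each $n\geq3$, whose second Stiefel-Whitney class survives in every finite cover. Chatterji-Mislin-Pittet \cite{CMP} later determined the connected complex Lie groups, and the connected amenable Lie groups, for which all flat bundles are virtually trivial. Real bundles with holonomy in $\GL(n,\Z)$, such as the cohomology bundles of families of closed manifolds, escape both of the known obstructions. Their rational Euler class vanishes by a theorem of Sullivan \cite{S75}, and their second Stiefel-Whitney class dies on a congruence subgroup. This raises the question of whether the Deligne-Sullivan theorem holds for them. To our knowledge the question has remained undecided.

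We show that the answer is no. Let $V$ be the flat bundle attached to the action of $\SL(n,\Z)$ on $\R^n$. Over the principal congruence subgroup $\Gamma(4)$ it is a spin bundle, so it has a characteristic class $\lambda=p_1/2$ in fourth integral cohomology. Our main result, Theorem \ref{theorem:Main}, states that
\[
\lambda(V)\neq0\ \text{ in } H^4(\Gamma;\Z)\quad\text{for every } n\geq5 \text{ and every finite index subgroup }\Gamma\subset\Gamma(4).
\]
In particular, $V$ is not stably trivial over any finite index subgroup of $\SL(n,\Z)$.

The classical characteristic classes do not detect this. By Proposition \ref{prop:SW} all Stiefel-Whitney classes of $V$ vanish on $\Gamma(4)$. On a deeper subgroup all integral Pontryagin classes vanish as well, and $V\oplus V$ is trivial. Our smallest example has rank five and a base of dimension four, and Proposition \ref{prop:Low} shows that there is no example of rank at most three or over a base of dimension at most three. Theorem \ref{theorem:Symmetric} applies the result to the locally symmetric manifolds $\Gamma\backslash\SL(n,\R)/\SO(n)$. They have parallelizable finite covers when $n\leq4$, but when $n\geq5$ is odd none of them is even stably parallelizable. We do not decide virtual triviality in rank four, nor virtual parallelizability for even $n\geq6$.

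The closest earlier argument is that of Deligne \cite{D78}, who uses the congruence subgroup property to compare a class of degree two with classes that come from the finite places. To make such a comparison in higher degree one needs to control $H^2$ of congruence subgroups. Calegari-Emerton \cite{CE16} proved that conjugation acts trivially on the $p$-adically completed homology of $\SL(n,\Z)$ in a fixed degree once $n$ is large, and Calegari \cite{C15} and Randal-Williams \cite{RW} studied the resulting stable groups by means of algebraic $K$-theory. We need this triviality in degree two, over all levels and for small $n$, and we derive it from a theorem of van der Kallen \cite{K77}. The other ingredient is a four-dimensional representation of the quaternion group of order $16$ that exists over every $\Z_p$ but not over $\R$. It prevents $\lambda$ from being inflated from a finite quotient. The cycle on which we see this corresponds to the element of order two in the group $K_3(\Z)\cong\Z/48$ of Lee-Szczarba \cite{LS76}, although the proof uses no information about $K_3$.

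Section \ref{sec:Notation} fixes notation, states the results we quote, and shows that the double cover of $\SL(n,\Z)$ splits over $\Gamma(4)$. Section \ref{sec:Central} studies central extensions of congruence subgroups. Its outcome is Proposition \ref{prop:Inflation}, which says that a degree three class on the double cover comes from a finite quotient as soon as it dies on a finite index subgroup. Section \ref{sec:Quaternion} constructs the quaternion group, first over each $\Z_p$ and then, in Proposition \ref{prop:Lift}, inside the profinite completion of the double cover. Section \ref{sec:Bundles} combines these two propositions to prove Theorems \ref{theorem:Main} and \ref{theorem:Symmetric}.

\section{Notation}\label{sec:Notation}

\subsection{Congruence Subgroups}

Let $G=\SL(n,\Z)$, let $\Gamma(N)$ be the kernel of reduction modulo $N$, and let $E_{ij}$ denote the matrix units. The group $\Gamma(4)$ is torsion-free, and $G$ is perfect for $n\geq3$. Coefficient modules carry the trivial action unless we say otherwise.

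\begin{theorem}\label{theorem:Arithmetic}
Let $\Gamma$ be a finite index subgroup of $G$.
\begin{enumerate}
\item {\rm(\cite{M65}, \cite{BMS67})} If $n\geq3$, then $\Gamma(N)$ is the normal closure of $1+NE_{12}$ in $G$, and $\Gamma$ contains some $\Gamma(N)$. The profinite completion of $G$ is $\SL(n,\widehat\Z)=\prod_p\SL(n,\Z_p)$.
\item {\rm(\cite{BS73})} If $\Gamma$ is torsion-free, then it has a finite classifying space and cohomological dimension $n(n-1)/2$.
\item {\rm(\cite[Theorem 1.8]{LS19}; see also \cite{BS})} If $n\geq3$ and $i<n-1$, then $H^i(\Gamma;\mathbb{C})$ is isomorphic to $H^i(\mathrm{SU}(n)/\SO(n);\mathbb{C})$. In particular, $H^3(\Gamma;\Q)=0$ for $n\geq5$.
\end{enumerate}
\end{theorem}

\subsection{Flat Bundles}

We use the same letter for a representation of a group and for the associated flat bundle over its classifying space. Thus $V$ denotes both the standard representation $\R^n$ and a bundle over $B\Gamma$ for each $\Gamma\subset G$. The rational Pontryagin classes of a flat bundle vanish \cite[Appendix C]{MS74}.

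\begin{theorem}[\cite{DS75}]\label{theorem:DS}
Every flat complex vector bundle over a finite complex is virtually trivial.
\end{theorem}

Applying this to a finite classifying space of $\Gamma(4)$, we obtain a finite index subgroup $\Gamma_0\subset\Gamma(4)$ over which $V\otimes\mathbb{C}$ is trivial. We fix such a subgroup. Over $\Gamma_0$ the bundle $V\oplus V$ is trivial and all integral Pontryagin classes of $V$ vanish.

\subsection{The Class $\lambda$}

For $n\geq3$ let $\widetilde{\SL}(n,\R)$ be the connected double cover of $\SL(n,\R)$, and let $C\cong\Z/2$ be the kernel of the covering map. The space $B\widetilde{\SL}(n,\R)\simeq B\Spin(n)$ is $3$-connected. For $n\geq5$ the group $H^4(B\Spin(n);\Z)$ is infinite cyclic. It has a generator $\lambda$, compatible with increasing $n$, such that
\begin{equation}\label{lambda}
2\lambda=p_1,\qquad \lambda\equiv w_4\pmod 2;
\end{equation}
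see \cite{T62}. For a spin bundle of smaller rank, $\lambda$ is defined after adding a trivial bundle. A bundle is \emph{string} if it is spin and $\lambda=0$.

For any group $P$ containing $C$ as a central subgroup, let $\mu:P\times C\to P$ be the multiplication map and let $\pr:P\times C\to P$ be the projection. Both are homomorphisms.

\begin{lemma}\label{lemma:SpinStructure}
Let $n\geq5$. Then $\mu^*\lambda=\pr^*\lambda$ in $H^4(B\Spin(n)\times BC;\Z)$. Consequently $\lambda$ does not depend on the choice of spin structure, and it vanishes for stably trivial bundles.
\end{lemma}

\noindent\textbf{Proof:} Since $B\Spin(n)$ is $3$-connected, the cohomology group in question is the direct sum of $H^4(B\Spin(n);\Z)$ and $H^4(BC;\Z)$. The difference $\mu^*\lambda-\pr^*\lambda$ restricts to zero on $B\Spin(n)$, so it lies in the second summand, on which reduction modulo $2$ is injective. The maps $\mu$ and $\pr$ induce the same vector bundle, so the difference vanishes modulo $2$ by (\ref{lambda}). The last assertion follows because $\mu$ induces the transitive action of $H^1(X;C)$ on the spin structures of an oriented bundle over $X$.\EndProof

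\subsection{The Splitting}\label{ssec:Splitting}

The double cover is known to split over a congruence subgroup. We include a short proof that treats all Stiefel-Whitney classes at once. The device of passing to a torus bundle comes from Sullivan \cite{S75}, and Clausen's product formula \cite{C11} is a related statement about spherical fibrations.

\begin{proposition}\label{prop:SW}
Let $W$ be a flat real vector bundle over a connected complex $X$ whose holonomy lies in $\GL(r,\Z)$ and is trivial modulo $4$. Then the total Stiefel-Whitney class $w(W)$ equals $1$.
\end{proposition}

\noindent\textbf{Proof:} By a theorem of Thom, mod $2$ homology classes are represented by closed smooth manifolds. So we may assume that $X$ is a closed connected smooth manifold. Let $q:Y\to X$ be the associated bundle with fiber $\R^r/\Z^r$. Then $TY\cong q^*(TX\oplus W)$ and $\pi_1(Y)=\Z^r\rtimes\pi_1(X)$.

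By hypothesis, reducing the first coordinate modulo $4$ is a homomorphism $\pi_1(Y)\to(\Z/4)^r$. Let $x_1,\ldots,x_r\in H^1(Y;\F_2)$ be the reductions of its components. They lift to $\Z/4$, so $\Sq^1x_i=0$. Hence $u=x_1\cdots x_r$ satisfies $\Sq(u)=u$. Since $u$ restricts to the top class of the fiber, we have $\langle q^*y\cdot u,[Y]\rangle=\langle y,[X]\rangle$ for all $y\in H^*(X;\F_2)$.

Wu's formula \cite[\S11]{MS74} says that $\langle\Sq(y)w(TX)^{-1},[X]\rangle=\langle y,[X]\rangle$. The same formula on $Y$, applied to $q^*y\cdot u$, gives
\[
\langle\Sq(y)\,w(TX)^{-1}w(W)^{-1},[X]\rangle=\langle y,[X]\rangle.
\]
The map $y\mapsto\Sq(y)w(TX)^{-1}$ is a bijection of $H^*(X;\F_2)$. Subtracting the two identities and using Poincar\'e duality, we find that $w(W)^{-1}=1$.\EndProof

Let $n\geq3$, let $\widetilde G$ be the preimage of $G$ in $\widetilde{\SL}(n,\R)$, and let $\widehat G$ be the profinite completion of $\widetilde G$. Lifts of $\mathrm{diag}(-1,-1,1,\ldots,1)$ and $\mathrm{diag}(1,-1,-1,1,\ldots,1)$ to $\Spin(n)$ do not commute. So $C$ consists of commutators, and $\widetilde G$ is perfect.

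The class of the extension $\widetilde G\to G$ is $w_2(V)$, so the extension splits over $\Gamma(4)$ by Proposition \ref{prop:SW}. Thus $\widetilde G$ has finite index subgroups that meet $C$ trivially. By Theorem \ref{theorem:Arithmetic}(1) we obtain a central extension
\begin{equation}\label{completion}
1\to C\to\widehat G\to\SL(n,\widehat\Z)\to1,
\end{equation}
in which the preimage of $G$ is $\widetilde G$.

\subsection{Steinberg Groups}

For a commutative ring $R$, the Steinberg group $\St(n,R)$ has generators $x_{ij}(r)$, where $i\neq j$ and $r\in R$. Its relations are $x_{ij}(r)x_{ij}(r')=x_{ij}(r+r')$ and
\[
[x_{ij}(r),x_{kl}(r')]=
\begin{cases}
1,&\text{if } j\neq k \text{ and } i\neq l;\\
x_{il}(rr'),&\text{if } j=k \text{ and } i\neq l.
\end{cases}
\]

\begin{theorem}[\cite{K77}]\label{theorem:Kallen}
If $R$ is commutative and $n\geq4$, then the kernel of the homomorphism $\St(n,R)\to\SL(n,R)$ given by $x_{ij}(r)\mapsto1+rE_{ij}$ is central.
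\end{theorem}

\section{Central Extensions}\label{sec:Central}

Throughout this section $n\geq4$.

\subsection{Lifting Transvections}

Let $\mathcal N$ be the set of $n\times n$ integer matrices $X$ of rank at most one with $X^2=0$. Such a matrix has the form $tvw$, where $t\in\Z$, $v$ is a primitive column, $w$ is a primitive row, and $wv=0$. Extend $v$ to a basis of $\ker w$ and then to a basis of $\Z^n$, changing the sign of one of the other basis vectors of $\ker w$ if necessary. This shows that $X$ is $G$-conjugate to $tE_{12}$.

For a positive integer $M$, let $S_M$ be the group with generators $\langle X\rangle$, for $X\in\mathcal N$, and relations
\begin{align}
\langle X\rangle\langle Y\rangle&=\langle X+Y\rangle&&\text{if } X+Y\in\mathcal N\text{ and }XY=YX=0,\label{R1}\\
\langle X\rangle\langle Y\rangle\langle X\rangle^{-1}&=\langle(1+MX)Y(1-MX)\rangle&&\text{for all }X,Y\in\mathcal N.\label{R2}
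\end{align}
This presentation is modeled on the one in \cite{K77}. The assignment $\langle X\rangle\mapsto1+MX$ defines a homomorphism $\pi:S_M\to\Gamma(M)$, which is surjective by Theorem \ref{theorem:Arithmetic}(1). Relation (\ref{R2}) gives
\[
\sigma\langle Y\rangle\sigma^{-1}=\langle\pi(\sigma)Y\pi(\sigma)^{-1}\rangle\qquad\text{for all }\sigma\in S_M,
\]
so the kernel $K_M$ of $\pi$ is central. The group $G$ acts on $S_M$ by $g\cdot\langle X\rangle=\langle gXg^{-1}\rangle$, and $\pi$ is equivariant.

\begin{proposition}\label{prop:Pushout}
Let $1\to\Z/m\to E\to\Gamma(N)\to1$ be a central extension and let $M=2mN$. Then $\pi:S_M\to\Gamma(M)$ lifts to a homomorphism $L:S_M\to E$.
\end{proposition}

\noindent\textbf{Proof:} For $X\in\mathcal N$ choose a lift $x\in E$ of $1+NX$, and put $L\langle X\rangle=x^{2m}$. This element lifts $1+MX$ and does not depend on the choice of $x$.

Let $X,Y$ be as in (\ref{R1}), with corresponding lifts $x,y$. Then $xy$ lifts $1+N(X+Y)$ and the commutator of $x$ and $y$ lies in $\Z/m$. Therefore
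\[
(xy)^{2m}=x^{2m}y^{2m}[y,x]^{m(2m-1)}=x^{2m}y^{2m},
\]
which is (\ref{R1}). For arbitrary $X,Y\in\mathcal N$, the conjugate of $y$ by $L\langle X\rangle$ is a lift of $1+N(1+MX)Y(1-MX)$. Raising it to the power $2m$ gives (\ref{R2}).\EndProof

\subsection{Invariance under Conjugation}

\begin{proposition}\label{prop:Kernel}
The group $G$ acts trivially on $K_M$.
\end{proposition}

\noindent\textbf{Proof:} Let $R=\{(s,s')\in\Z\times\Z\mid s\equiv s'\ (\text{mod }M)\}$, and regard $\SL(n,R)$ as a subgroup of $G\times G$. Define a homomorphism
\[
\Pi:S_M\rtimes G\to\SL(n,R),\qquad\Pi(\sigma,g)=(g,\pi(\sigma)g).
\]
We claim that the natural map $\St(n,R)\to\SL(n,R)$ lifts along $\Pi$ to a homomorphism
\begin{equation}\label{Phi}
\Phi:\St(n,R)\to S_M\rtimes G,\qquad\Phi\big(x_{ij}(s,s+Mt)\big)=\big(\langle tE_{ij}\rangle,1+sE_{ij}\big).
\end{equation}

Fix a total order $\prec$ on $\{1,\ldots,n\}$. Let $S^{\prec}\subset S_M$ be generated by the $\langle tE_{ij}\rangle$ with $i\prec j$, and let $U^\prec\subset G$ be generated by the $1+sE_{ij}$ with $i\prec j$. For $i\prec j$ and $k\prec l$, relation (\ref{R1}) gives
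\begin{equation}\label{conjugation}
(1+sE_{kl})\cdot\langle tE_{ij}\rangle=
\begin{cases}
\langle tE_{ij}\rangle\langle stE_{kj}\rangle,&\text{if } l=i;\\
\langle tE_{ij}\rangle\langle-stE_{il}\rangle,&\text{if } k=j;\\
\langle tE_{ij}\rangle,&\text{otherwise.}
\end{cases}
\end{equation}
So $U^\prec$ preserves $S^\prec$. By (\ref{R1}) the element $\langle tE_{ij}\rangle$ is additive in $t$. By (\ref{R2}) and (\ref{conjugation}), the generators of $S^\prec$ satisfy the same commutator relations as the matrices $1+MtE_{ij}$. Hence every element of $S^\prec$ can be written as a product $\prod_{i\prec j}\langle t_{ij}E_{ij}\rangle$, with the factors in a fixed order of increasing distance between $i$ and $j$. The image of this product under $\pi$ determines the integers $t_{ij}$. It follows that $\Pi$ is injective on $S^\prec\rtimes U^\prec$.

For each defining relation of $\St(n,R)$ there is an order $\prec$ such that the relation involves only generators $x_{ij}$ with $i\prec j$. The corresponding elements in (\ref{Phi}) lie in $S^\prec\rtimes U^\prec$, and their images under $\Pi$ satisfy the relation. So they satisfy it themselves, which proves the claim.

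The image of $\Phi$ contains $G$ and every $\langle tE_{12}\rangle$. Each generator of $S_M$ lies in the $G$-orbit of some $\langle tE_{12}\rangle$, so $\Phi$ is surjective. Now let $\sigma\in K_M$, and choose $\xi\in\St(n,R)$ with $\Phi(\xi)=(\sigma,1)$. Then $\Pi\Phi(\xi)=1$, so $\xi$ is central by Theorem \ref{theorem:Kallen}. Thus $(\sigma,1)$ is central in $S_M\rtimes G$, and $G$ fixes $\sigma$.\EndProof

\begin{proposition}\label{prop:Invariance}
For every $e\in H^2(\Gamma(N);\Q/\Z)$ there is a multiple $M$ of $N$ such that the restriction of $e$ to $\Gamma(M)$ is invariant under conjugation by $G$.
\end{proposition}

\noindent\textbf{Proof:} The group $H_2(\Gamma(N);\Z)$ is finitely generated, so $e$ comes from the class of a central extension $E$ by some $\Z/m$. Let $M$ and $L$ be as in Proposition \ref{prop:Pushout}. The restriction of $E$ to $\Gamma(M)$ is the pushout of $S_M$ along $L:K_M\to\Z/m$. Each $g\in G$ defines an automorphism of $S_M$ that covers conjugation by $g$ and is the identity on $K_M$, by Proposition \ref{prop:Kernel}. Hence the class of $S_M$ in $H^2(\Gamma(M);K_M)$ is $G$-invariant, and so is its image under $L$.\EndProof

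\subsection{Classes of Degree Three}

\begin{proposition}\label{prop:Inflation}
Let $c\in H^3(\widetilde G;\Q/\Z)$ vanish on a finite index subgroup of $\widetilde G$.
\begin{enumerate}
\item There are a finite quotient $P$ of $\widetilde G$, into which $C$ injects, and a class $\gamma\in H^3(P;\Q/\Z)$ that inflates to $c$.
\item If moreover $\mu^*c=\pr^*c$ on $\widetilde G\times C$, then $P$ and $\gamma$ can be chosen so that $\mu^*\gamma=\pr^*\gamma$ on $P\times C$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof:} Let $\Delta$ run over the finite index normal subgroups of $\widetilde G$ that meet $C$ trivially. By Subsection \ref{ssec:Splitting} these are cofinal among all finite index subgroups. Put $\mathcal H^j=\varinjlim_\Delta H^j(\Delta;\Q/\Z)$, with the conjugation action. The direct limit of the Hochschild-Serre spectral sequences for $\Delta\subset\widetilde G$ is a spectral sequence
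\[
E_2^{i,j}=H^i_{\mathrm{cts}}(\widehat G;\mathcal H^j)\Longrightarrow H^{i+j}(\widetilde G;\Q/\Z).
\]

Each $\Delta$ is finitely generated, so a homomorphism $\Delta\to\Q/\Z$ vanishes on a finite index subgroup. Hence $\mathcal H^1=0$ and $E_2^{2,1}=0$.

Projection identifies each $\Delta$, compatibly with conjugation, with a finite index normal subgroup of $G$. By Theorem \ref{theorem:Arithmetic}(1) we get $\mathcal H^2=\varinjlim_NH^2(\Gamma(N);\Q/\Z)$, and the action on this group is trivial by Proposition \ref{prop:Invariance}. So $E_2^{1,2}$ is the group of continuous homomorphisms from $\widehat G$ to the discrete abelian group $\mathcal H^2$. It vanishes because $\widetilde G$ is perfect.

It follows that the sequence
\[
H^3_{\mathrm{cts}}(\widehat G;\Q/\Z)\to H^3(\widetilde G;\Q/\Z)\to\mathcal H^3
\]
is exact. The image of $c$ in $\mathcal H^3$ is zero, and this proves (1).

For any perfect group $P$, the K\"unneth formula gives a natural decomposition of $H_3(P\times C)$ as $H_3(P)\oplus(H_2(P)\otimes\Z/2)\oplus H_3(C)$. Dualizing, we obtain a natural decomposition
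\[
H^3(P\times C;\Q/\Z)=H^3(P;\Q/\Z)\oplus H^2(P;\Z/2)\oplus H^3(C;\Q/\Z).
\]
Take $P$ and $\gamma$ from (1), and consider $\delta=\mu^*\gamma-\pr^*\gamma$. Its first component is zero, since $\mu$ and $\pr$ agree on $P\times1$. By hypothesis $\delta$ inflates to zero on $\widetilde G\times C$. So its third component is zero, and its second component is the class of a central extension $P^\sharp\to P$ by $\Z/2$ such that $\widetilde G\to P$ lifts to $P^\sharp$. Replace $P$ by the image of $\widetilde G$ in $P^\sharp$, and $\gamma$ by its inflation. The second component then vanishes too, and this proves (2).\EndProof

\section{The Quaternion Group of Order $16$}\label{sec:Quaternion}

\subsection{Preliminaries}

Let
\begin{equation}\label{presentation}
Q=\langle a,b\mid a^4=b^2=(ab)^2\rangle.
\end{equation}
The relations imply $bab^{-1}=a^{-1}$ and $a^8=1$, and $Q$ is the generalized quaternion group of order $16$. Its center is $\langle a^4\rangle$. Let $\theta$ be the automorphism of $Q$ with $\theta(a)=a^5$ and $\theta(b)=b$.

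\begin{lemma}\label{lemma:Invariant}
A $\theta$-invariant class in $H^3(Q;\Q/\Z)$ restricts to zero on $\langle a^4\rangle$.
\end{lemma}

\noindent\textbf{Proof:} For a finite group the Bockstein identifies $H^3(\,\cdot\,;\Q/\Z)$ with $H^4(\,\cdot\,;\Z)$, so we work with the latter. Let $\tau:Q\to\mathrm{SU}(2)$ be a faithful representation. It defines a free action on $S^3$, so $H^4(Q;\Z)$ is cyclic of order $16$ and is generated by $c_2(\tau)$.

The character of $\tau$ vanishes outside $\langle a\rangle$. Comparing characters, we see that $\tau\circ\theta=\psi^5\tau$, where $\psi^5$ is the Adams operation. By the splitting principle $c_2(\psi^5\tau)=25c_2(\tau)$, so $\theta$ acts on $\Z/16$ as multiplication by $9$. An invariant class is therefore divisible by $2$, and it restricts to zero in $H^4(\langle a^4\rangle;\Z)=\Z/2$.\EndProof

\subsection{Representations over $\Z_p$}

\begin{proposition}\label{prop:Local}
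For every prime $p$ there is a homomorphism $\rho_p:Q\to\SL(4,\Z_p)$ such that:
\begin{enumerate}
\item $\rho_p(a^4)=-1$;
\item $\rho_p\circ\theta$ is conjugate to $\rho_p$ under $\GL(4,\Z_p)$;
\item $\rho_p(a^2)$, $\rho_p(b)$, and $\rho_p(ab)$ are conjugate in $\SL(4,\Z_p)$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof:} Let $\mathbb H_p$ be the algebra of Hamilton quaternions over $\Q_p$, with basis $1,\mathbf i,\mathbf j,\mathbf k$. For odd $p$ it is split, so it is isomorphic to the quaternion algebra $(2,1)$. For $p=2$ it is a division algebra, so it is isomorphic to $(2,5)$, because the Hilbert symbol $(2,5)_2$ equals $-1$. In both cases there are $s,t\in\mathbb H_p$ with
\[
s^2=2,\qquad t^2\in\Z_p^\times,\qquad st=-ts.
\]
Define linear operators on the four-dimensional space $\mathbb H_p$ by
\[
A(v)=(1+\mathbf i)vs^{-1},\qquad B(v)=\mathbf jv,\qquad T(v)=vt.
\]
Then $A^2(v)=\mathbf iv$ and $AB(v)=(\mathbf j+\mathbf k)vs^{-1}$. Hence
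\[
A^4=B^2=(AB)^2=-1,\qquad TAT^{-1}=-A=A^5,\qquad TBT^{-1}=B.
\]
Thus $a\mapsto A$, $b\mapsto B$ defines a representation $\rho_p$ of $Q$, and $T$ conjugates it to $\rho_p\circ\theta$. Since $T^2$ is a scalar in $\Z_p^\times$, the group generated by $A$, $B$, and $T$ has compact closure and preserves a lattice. Using a basis of this lattice, we regard all three operators as elements of $\GL(4,\Z_p)$.

The trace of an operator $v\mapsto xvy$ is the product of the reduced traces of $x$ and $y$. So $A^2$, $B$, and $AB$ have trace zero, and each has characteristic polynomial $(x^2+1)^2$. In particular $\det B=\det AB=1$, and $\rho_p$ takes values in $\SL(4,\Z_p)$. This proves (1) and (2).

Let $\mathcal O=\Z_p[x]/(x^2+1)$, which is either a discrete valuation ring or $\Z_p\times\Z_p$. Let $(J,J')$ be one of the pairs $(A^2,B)$ and $(B,AB)$. Both $J$ and $J'$ make $\Z_p^4$ a free $\mathcal O$-module of rank two, so $hJh^{-1}=J'$ for some $h\in\GL(4,\Z_p)$. We may multiply $h$ on the right by any element of the centralizer $\GL(2,\mathcal O)$ of $J$. The determinants over $\Z_p$ of these elements are the norms of the units of $\mathcal O$. If $p$ is odd then every unit of $\Z_p$ is such a norm, and (3) follows.

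Suppose that $p=2$. The operator $J+J'$ satisfies $(J+J')J=J'(J+J')$. For the first pair it is left multiplication by $\mathbf i+\mathbf j$, which has determinant $4$. For the second pair it is $(1+A)B$. The polynomial $x^4+1$ is irreducible over $\Q_2$, so it is the characteristic polynomial of $A$, and $\det((1+A)B)=2$. Both $4$ and $2$ are norms from $\Q_2(\sqrt{-1})$. The operator $h^{-1}(J+J')$ commutes with $J$, so its determinant is also a norm. Therefore $\det h$ is a norm. Being a unit, it is the norm of a unit of $\mathcal O$, and again we can arrange that $\det h=1$.\EndProof

\textbf{Remark:} No real quaternion of trace zero has square $2$, so this construction is not available over $\R$.

\subsection{Lifting to the Double Cover}

Let $n\geq5$, embed $\SL(4)$ in $\SL(n)$ as the upper left block, and let
\[
\varepsilon=\mathrm{diag}(-1,-1,-1,-1,1,\ldots,1)\in G.
\]

\begin{proposition}\label{prop:Lift}
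There are homomorphisms $\varphi:Q\to\widehat G$ and $\chi:Q\to C$, and an element $h\in\widehat G$, such that:
\begin{enumerate}
\item $\varphi(a^4)$ lies in $\widetilde G$ and is a lift of $\varepsilon$;
\item $h\varphi(\theta(x))h^{-1}=\varphi(x)\chi(x)$ for all $x\in Q$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof:} Let $\rho=(\rho_p)_p:Q\to\SL(4,\widehat\Z)$, so that $\rho(a^4)=\varepsilon$. Let $\widehat G_4$ be the preimage of $\SL(4,\widehat\Z)$ in (\ref{completion}). The element $\varepsilon$ is central in $\SL(4,\widehat\Z)$, so taking commutators with a lift of $\varepsilon$ defines a continuous homomorphism $\SL(4,\widehat\Z)\to C$. This homomorphism is trivial, because $\SL(4,\Z)$ is perfect and dense. Thus both lifts of $\varepsilon$ are central in $\widehat G_4$.

Choose lifts $\tilde a,\tilde b\in\widehat G_4$ of $\rho(a),\rho(b)$. The elements $\tilde a^2$, $\tilde b$, and $\tilde a\tilde b$ have conjugate images in $\SL(4,\widehat\Z)$ by Proposition \ref{prop:Local}(3). Two lifts of the same element have the same square, so $\tilde a^4$, $\tilde b^2$, and $(\tilde a\tilde b)^2$ are conjugate in $\widehat G_4$. Each of them lifts $\varepsilon$ and is therefore central, so they are equal. By (\ref{presentation}), the assignment $a\mapsto\tilde a$, $b\mapsto\tilde b$ defines a homomorphism $\varphi$ lifting $\rho$. It satisfies (1), since $\widetilde G$ is the full preimage of $G$.

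By Proposition \ref{prop:Local}(2), some $g\in\GL(4,\widehat\Z)$ conjugates $\rho\circ\theta$ to $\rho$. Let $h\in\widehat G$ be a lift of $\mathrm{diag}(g,(\det g)^{-1},1,\ldots,1)$. Then $h(\varphi\circ\theta)h^{-1}$ and $\varphi$ are two homomorphisms lifting $\rho$, so they differ by a homomorphism $\chi:Q\to C$.\EndProof

\section{Flat Bundles with Integral Holonomy}\label{sec:Bundles}

\subsection{Small Rank and Small Dimension}

\begin{proposition}\label{prop:Low}
Let $W$ be a flat real vector bundle with holonomy in $\GL(n,\Z)$ over a connected finite complex $X$. If $n\leq3$ or $\dim X\leq3$, then $W$ is virtually trivial.
\end{proposition}

\noindent\textbf{Proof:} After passing to a finite cover we may assume that $W$ is pulled back from the bundle $V$ over $B\Gamma(4)$. If $n\leq2$, then $\Gamma(4)$ is trivial or free, so the oriented bundle $V$ is trivial. If $n\geq3$, then $V$ is spin by Proposition \ref{prop:SW}. Since $B\Spin(n)$ is $3$-connected, the obstructions to trivializing a spin bundle lie in degrees at least four. They vanish on $X$ if $\dim X\leq3$. They vanish on $B\Gamma(4)$ if $n=3$, by Theorem \ref{theorem:Arithmetic}(2).\EndProof

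\subsection{The Standard Bundle}

\begin{theorem}\label{theorem:Main}
Let $n\geq5$.
\begin{enumerate}
\item For every finite index subgroup $\Gamma\subset\Gamma(4)$, the class $\lambda(V)\in H^4(\Gamma;\Z)$ is nonzero. If $\Gamma\subset\Gamma_0$, then it has order exactly two.
\item For every finite index subgroup $\Gamma\subset\SL(n,\Z)$, the bundle $V$ is stably nontrivial over the $4$-skeleton of $B\Gamma$.
\item There is a finite complex of dimension four carrying a flat $\R^n$-bundle with holonomy in $\SL(n,\Z)$ that is stably nontrivial on every finite cover. It can be chosen so that all Stiefel-Whitney classes and all integral Pontryagin classes of the bundle vanish.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof:} Pull $\lambda$ back to $H^4(\widetilde G;\Z)$ along the inclusion $\widetilde G\subset\widetilde{\SL}(n,\R)$. Since $V$ is flat and $2\lambda=p_1(V)$, the image of $\lambda$ in $H^4(\widetilde G;\Q)$ is zero. Hence $\lambda=\beta c$ for some $c\in H^3(\widetilde G;\Q/\Z)$, where $\beta$ is the Bockstein of $0\to\Z\to\Q\to\Q/\Z\to0$.

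Finite normal subgroups do not affect rational cohomology. So by Theorem \ref{theorem:Arithmetic}(3), the group $H^3(\,\cdot\,;\Q)$ vanishes for every finite index subgroup of $\widetilde G$ and for $\widetilde G\times C$. For all of these groups $\beta$ is therefore injective on $H^3(\,\cdot\,;\Q/\Z)$. In particular, Lemma \ref{lemma:SpinStructure} implies that $\mu^*c=\pr^*c$.

Suppose that $\lambda(V)=0$ on some finite index subgroup $\Gamma\subset\Gamma(4)$. Then $\lambda$ vanishes on a lift of $\Gamma$ to $\widetilde G$, and hence so does $c$. Proposition \ref{prop:Inflation} provides a finite quotient $P$ of $\widetilde G$ and a class $\gamma\in H^3(P;\Q/\Z)$ that inflates to $c$ and satisfies $\mu^*\gamma=\pr^*\gamma$.

Take $\varphi$ and $\chi$ from Proposition \ref{prop:Lift}, and let $\bar\varphi:Q\to P$ be the composite of $\varphi$ with $\widehat G\to P$. The homomorphism $\bar\varphi\circ\theta$ is conjugate in $P$ to $\mu\circ(\bar\varphi,\chi)$. Inner automorphisms act trivially on cohomology, so
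\[
\theta^*\bar\varphi^*\gamma=(\bar\varphi,\chi)^*\mu^*\gamma=(\bar\varphi,\chi)^*\pr^*\gamma=\bar\varphi^*\gamma.
\]
By Lemma \ref{lemma:Invariant}, the class $\bar\varphi^*\gamma$ vanishes on $\langle a^4\rangle$. The element $z=\varphi(a^4)$ has order two and lies in $\widetilde G$, where $\gamma$ inflates to $c$. It follows that $c$ vanishes on $\langle z\rangle$. So does $\lambda=\beta c$, and by (\ref{lambda}) so does $w_4(V)$.

However, $z$ acts on $V$ as $\varepsilon$. If $x$ denotes the generator of $H^*(\langle z\rangle;\F_2)=\F_2[x]$, then the restriction of $w(V)$ to $\langle z\rangle$ is
\[
(1+x)^4=1+x^4.
\]
This is a contradiction, so $\lambda(V)\neq0$ on $\Gamma$. If $\Gamma\subset\Gamma_0$, then $2\lambda(V)=p_1(V)=0$. This proves (1).

For (2), suppose that $V$ is stably trivial over the $4$-skeleton of $B\Gamma$. Passing to a cover, we may assume that $\Gamma\subset\Gamma(4)$. By Lemma \ref{lemma:SpinStructure} the class $\lambda(V)$ vanishes on the $4$-skeleton. Restriction to the $4$-skeleton is injective on $H^4$, so this contradicts (1).

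For (3), take the $4$-skeleton of a finite classifying space of $\Gamma_0$. Its connected finite covers are $4$-skeleta of classifying spaces of finite index subgroups, so (2) applies to them. The Stiefel-Whitney classes vanish by Proposition \ref{prop:SW}, and the Pontryagin classes vanish by the choice of $\Gamma_0$.\EndProof

\subsection{Locally Symmetric Spaces}

For a torsion-free finite index subgroup $\Gamma\subset\SL(n,\Z)$, where $n\geq2$, let $M_\Gamma$ be the manifold $\Gamma\backslash\SL(n,\R)/\SO(n)$. It is a classifying space for $\Gamma$. A manifold is string if its tangent bundle is.

\begin{theorem}\label{theorem:Symmetric}
Let $n\geq2$.
\begin{enumerate}
\item If $\Gamma\subset\Gamma_0$, then all Stiefel-Whitney classes and all integral Pontryagin classes of $M_\Gamma$ vanish.
\item Some $M_\Gamma$ is string if and only if $n$ is even or $n=3$.
\item If $n\leq4$, then some $M_\Gamma$ is parallelizable. If $n\geq5$ is odd, then no $M_\Gamma$ is stably parallelizable.
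\end{enumerate}
\end{theorem}

\noindent\textbf{Proof:} The product $M_\Gamma\times\R_{>0}$ is the quotient by $\Gamma$ of the open cone of positive definite tensors in $\Sym^2V$. Hence
\begin{equation}\label{tangent}
TM_\Gamma\oplus\R\cong\Sym^2V.
\end{equation}
Suppose that $\Gamma\subset\Gamma_0$. Then the holonomy of $\Sym^2V$ is trivial modulo $4$, and the complexification $\Sym^2(V\otimes\mathbb{C})$ is a trivial bundle. Together with Proposition \ref{prop:SW}, this proves (1).

The properties in (2) and (3) pass to finite covers, so it suffices to consider $\Gamma\subset\Gamma_0$. If $n\leq3$, then $V$ is trivial over $\Gamma$ by the proof of Proposition \ref{prop:Low}, and $TM_\Gamma$ is stably trivial by (\ref{tangent}).

Let $n\geq4$, and let $y_1,\ldots,y_n$ be the weights of $V\otimes\mathbb{C}$ on a maximal torus of $\Spin(n)$. Their sum is zero, so
\[
\sum_{i\leq j}(y_i+y_j)^2=(n+2)\sum_iy_i^2.
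\]
Thus $2\lambda(\Sym^2V)=(n+2)p_1(V)$ in the torsion-free group $H^4(B\Spin(n);\Z)$. Dividing by two and pulling back to $M_\Gamma$, we obtain
\[
\lambda(TM_\Gamma)=(n+2)\lambda(V).
\]
Since $2\lambda(V)=p_1(V)=0$ on $\Gamma$, this class vanishes when $n$ is even. When $n\geq5$ is odd it equals $\lambda(V)$, which is nonzero by Theorem \ref{theorem:Main}. This proves (2) and the second assertion of (3).

The groups $\pi_i(B\mathrm O)$ vanish for $i=5,6,7$, so the obstructions to stably trivializing a string bundle lie in degrees at least eight. For $n=4$ the cohomological dimension of $\Gamma$ is six, and so $TM_\Gamma$ is stably trivial in this case too. Finally, $M_\Gamma$ is connected and noncompact, so it has the homotopy type of a complex of smaller dimension. A stably trivial tangent bundle is therefore trivial, which completes the proof of (3).\EndProof

\begin{thebibliography}{99}

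\bibitem{BS} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem{BMS67} H. Bass, J. Milnor, and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem{BS73} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{C15} F. Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. \textbf{19} (2015), 3149--3191.

\bibitem{CE16} F. Calegari and M. Emerton, \emph{Homological stability for completed homology}, Math. Ann. \textbf{364} (2016), 1025--1041.

\bibitem{CMP} I. Chatterji, G. Mislin, and Ch. Pittet, \emph{Flat bundles with complex analytic holonomy}, arXiv:1308.1412.

\bibitem{C11} D. Clausen, \emph{$p$-adic $J$-homomorphisms and a product formula}, arXiv:1110.5851.

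\bibitem{D78} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 203--208.

\bibitem{DS75} P. Deligne and D. Sullivan, \emph{Fibr\'es vectoriels complexes \`a groupe structural discret}, C. R. Acad. Sci. Paris S\'er. A \textbf{281} (1975), 1081--1083.

\bibitem{K77} W. van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. \textbf{39} (1977), 304--312.

\bibitem{LS76} R. Lee and R. H. Szczarba, \emph{The group $K_3(\Z)$ is cyclic of order forty-eight}, Ann. of Math. \textbf{104} (1976), 31--60.

\bibitem{LS19} J.-S. Li and B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. \textbf{62} (2019), 2287--2308; arXiv:1901.00719.

\bibitem{M65} J. Mennicke, \emph{Finite factor groups of the unimodular group}, Ann. of Math. \textbf{81} (1965), 31--37.

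\bibitem{M79} J. Millson, \emph{Real vector bundles with discrete structure group}, Topology \textbf{18} (1979), 83--89.

\bibitem{M58} J. Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958), 215--223.

\bibitem{MS74} J. Milnor and J. Stasheff, \emph{Characteristic Classes}, Ann. of Math. Studies 76, Princeton University Press, 1974.

\bibitem{RW} O. Randal-Williams, \emph{Stable cohomology of congruence subgroups}, arXiv:2203.01697.

\bibitem{S75} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $\SL_n(\Z)$ est nulle}, C. R. Acad. Sci. Paris S\'er. A \textbf{281} (1975), 17--18.

\bibitem{T62} E. Thomas, \emph{On the cohomology groups of the classifying space for the stable spinor group}, Bol. Soc. Mat. Mexicana (2) \textbf{7} (1962), 57--69.

\end{thebibliography}

\end{document}
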